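\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{claim}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Even powers of graphs embedded in surfaces]{On the chromatic number of even powers of graphs embedded in surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wegner conjectured in 1977 that the square of a planar graph of maximum degree $\Delta\ge 8$ has chromatic number at most $\lfloor 3\Delta/2\rfloor+1$. We prove this for all sufficiently large $\Delta$. More generally, fix a surface and an even integer $k$, and let $M$ be the Moore bound for degree $\Delta$ and diameter $k/2$. For large $\Delta$, every graph $G$ of maximum degree $\Delta$ embedded in the surface satisfies
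\[\chi(G^k)\le\lfloor (3M-1)/2\rfloor,\]
and planar graphs attain this bound. In fact, $\chi(G^k)$ equals the clique number of $G^k$ whenever it exceeds $(\frac54+o(1))M$, and the constant $\frac54$ is optimal. The same argument proves Borodin's Cyclic Colouring Conjecture for sufficiently large maximum face size.
\end{abstract}

\maketitle

\section{Introduction}

The distance colouring problem asks how many colours are needed for a graph $G$ of maximum degree $\Delta$ if vertices at distance at most $k$ must receive distinct colours. This number is the chromatic number $\chi(G^k)$ of the $k$th power of $G$. A ball of radius $d$ has at most
\[M(\Delta,d):=1+\Delta\sum_{i=0}^{d-1}(\Delta-1)^i\]
vertices, the \emph{Moore bound}, and it is a clique in $G^{2d}$. A graph of diameter $k$ needs one colour per vertex, so the problem extends the degree--diameter problem. Cranston \cite{Cra} surveys the area.

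For planar graphs, Wegner \cite{Weg} conjectured that $\chi(G^2)$ is at most $7$ if $\Delta=3$, at most $\Delta+5$ if $4\le\Delta\le7$, and at most $\lfloor 3\Delta/2\rfloor+1$ if $\Delta\ge8$. The case $\Delta=3$ was settled by Thomassen \cite{Tho} and by Hartke, Jahanbekam and Thomas \cite{HJT}. To our knowledge it is the only degree for which the conjecture has been proved. Molloy and Salavatipour \cite{MS} obtained the bound $\lceil 5\Delta/3\rceil+78$. Havet, van den Heuvel, McDiarmid and Reed \cite{HHMR} obtained $(\frac32+o(1))\Delta$, even for list colouring and for graphs with no $K_{3,t}$ minor. Amini, Esperet and van den Heuvel \cite{AEH} proved this asymptotic bound for a more general colouring problem on surfaces.

Less is known for higher powers. Agnarsson and Halld\'orsson \cite{AH} showed that planar graphs satisfy $\chi(G^k)=O(\Delta^{\lfloor k/2\rfloor})$ for fixed $k$. The degree--diameter problem is better understood. For even $k$ and $\Delta\in\Omega(k)$, Tishchenko \cite{Tis} proved that the largest planar graph of maximum degree $\Delta$ and diameter $k$ has exactly
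\begin{equation}\label{eq:Tis}
\Big\lfloor \frac{3\Delta}{2}\cdot\frac{(\Delta-1)^{k/2}-1}{\Delta-2}\Big\rfloor+1=\Big\lfloor\frac{3M(\Delta,k/2)-1}{2}\Big\rfloor
\end{equation}
vertices. For $k=2$ this is Wegner's number, and the result is due to Hell and Seyffarth \cite{HS}. Nevo, Pineda-Villavicencio and Wood \cite{NPW} proved that on a fixed surface the maximum order is $O(\Delta^{\lfloor k/2\rfloor})$ for large $\Delta$, with a constant independent of $k$.

Our main result is that the number \eqref{eq:Tis} also answers the colouring problem, on every surface.

\begin{thm}\label{thm:main}
For every surface $\Sigma$ and every even $k\ge2$ there exists $\Delta_0$ such that, for $\Delta\ge\Delta_0$, every graph $G$ of maximum degree at most $\Delta$ embeddable in $\Sigma$ satisfies
\[\chi(G^k)\le\Big\lfloor\frac{3M(\Delta,k/2)-1}{2}\Big\rfloor.\]
In particular, Wegner's conjecture holds for all sufficiently large $\Delta$.
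\end{thm}

The same proof describes $\chi(G^k)$ for each individual graph. Write $\omega$ for the clique number and $\chi_f$ for the fractional chromatic number. A graph of Euler genus $g$ has no $K_{3,2g+3}$ minor \cite{MT}, so the next statement covers all surfaces.

\begin{thm}\label{thm:structure}
For every $t\ge1$, every even $k\ge 2$ and every $\eps>0$ there exists $\Delta_0$ with the following property. If $\Delta\ge\Delta_0$, $M=M(\Delta,k/2)$, and $G$ has maximum degree at most $\Delta$ and no $K_{3,t}$ minor, then
\[\chi(G^k)\le\max\{\omega(G^k),(\tfrac54+\eps)M\}\qquad\text{and}\qquad \chi(G^k)\le\chi_f(G^k)+\eps M.\]
\end{thm}

Both theorems are sharp for planar graphs. For Theorem~\ref{thm:main} this follows from \eqref{eq:Tis}. For the constant $\frac54$, take five rooted trees of depth $k/2$, in which the root has $2\lfloor\Delta/2\rfloor$ children and every other internal vertex has $\Delta-1$ children. Arrange the trees cyclically, and identify the right half of the leaves of each tree with the left half of the leaves of the next, in reverse order. The resulting planar graph has five groups of $n=(\frac12-o(1))M$ identified leaves, and $o(M)$ other vertices. Two leaves are within distance $k$ exactly when their groups are equal or consecutive. Hence $\chi(G^k)\ge5n/2$, whereas $\omega(G^k)\le 2n+o(M)$.

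A \emph{cyclic colouring} of an embedded graph gives distinct colours to any two vertices on a common face. The notion is due to Ore and Plummer \cite{OP}. Borodin \cite{Bor} conjectured that $\lfloor3\Delta^*/2\rfloor$ colours suffice for a plane graph with at most $\Delta^*$ vertices on each face. This is known for $\Delta^*\in\{3,4,6\}$, see \cite{HK}, and it holds up to a factor $1+o(1)$ by \cite{AEH}.

\begin{thm}\label{thm:cyclic}
For every surface $\Sigma$ and all sufficiently large $\Delta^*$, every graph embedded in $\Sigma$ with at most $\Delta^*$ vertices on each face has a cyclic colouring with $\lfloor3\Delta^*/2\rfloor$ colours.
\end{thm}

We take the idea of deep vertices from \cite{NPW}. There, a breadth-first tree and its dual tree give a tree decomposition whose bags are separators made of a few shortest paths. Few vertices are at distance less than $k/2$ from a given separator vertex. The remaining, \emph{deep}, vertices can only interact across the separator by meeting on it, at distance exactly $k/2$ from each. In \cite{NPW} this is applied to one separator in a graph of diameter $k$. We combine deep vertices with a weak colouring order, which shows that $G^k$ is a line graph up to a sparse error. The reduction of square colouring to edge-colouring is also central to \cite{HHMR,AEH}. The new ingredients are a system of palettes that absorbs the sparse error, and an exact treatment of the dense triangles of the underlying multigraph.

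Section~\ref{sec:sep} turns the separators into a vertex ordering and bounds the number of vertices close to three given vertices. Section~\ref{sec:proof} proves the three theorems, and Section~\ref{sec:end} lists what remains open.

\section{Separators and orderings in graphs on surfaces}\label{sec:sep}

A \emph{layering} of a graph is a partition of its vertices into sets $L_0,L_1,\dots$ such that each edge lies within one layer or between consecutive layers. We use the following result of Dujmovi\'c, Morin and Wood.

\begin{lem}[\cite{DMW}]\label{lem:layered}
For every $t$ there exists $\ell$ such that every graph with no $K_{3,t}$ minor has a layering and a tree decomposition in which each bag has at most $\ell$ vertices in each layer. For graphs of Euler genus $g$ one can take $\ell=2g+3$.
\end{lem}

The first statement is a special case of their theorem on graphs that exclude an apex graph. On a surface, the decomposition is the one used in \cite[Thm.~3]{NPW}. Each bag is a union of $2g+3$ root paths in a breadth-first tree of a triangulation, and the layers are the levels of that tree.

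Given a linear order on $V(G)$, let $W_\rho(v)$ be the set of vertices $p$ such that some walk of length at most $\rho$ from $v$ to $p$ has no vertex smaller than $p$. This is weak reachability in the sense of Kierstead and Yang \cite{KY}, which was applied to graph powers in \cite{KYY}. The next lemma is known \cite{KY,HW}. We give the proof to show how the separators enter.

\begin{lem}\label{lem:order}
For all $t$ and $\rho$ there exists $c_0$ such that every graph with no $K_{3,t}$ minor has a linear order with $|W_\rho(v)|\le c_0$ for every vertex $v$.
\end{lem}

\begin{proof}
Root the tree decomposition from Lemma~\ref{lem:layered}. The \emph{home} of a vertex is the node closest to the root whose bag contains it. Order the vertices by the depth of their homes, breaking ties arbitrarily.

Consider a walk starting at a vertex $v$ with home $z$, and let $p$ be its first vertex smaller than $v$. A neighbour of a vertex whose home is in the subtree rooted at $z$ either has its home in that subtree, or lies in the bag of $z$ and is smaller than $v$. So all vertices before $p$ have their homes in the subtree. It follows that $p$ lies in the bag of $z$, since a vertex smaller than $v$ with its home in the subtree has home $z$. If the walk has length at most $\rho$, then $p$ lies in one of $2\rho+1$ layers, and there are fewer than $(2\rho+1)\ell$ choices for $p$. The running minimum of the walk changes at most $\rho$ times, so $c_0=((2\rho+1)\ell)^\rho$ suffices.
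\end{proof}

Let $B(v,j)$ be the set of vertices at distance at most $j$ from $v$ in $G$. Given an integer $d\ge1$ and a set $X\subseteq V(G)$, put
\[C(v):=X\cap B(v,d)\qquad\text{and}\qquad C^-(v):=X\cap B(v,d-1).\]
Two distinct vertices of $X$ are adjacent in $G^{2d}$ exactly when some $C(v)$ contains both. We call the sets $C(v)$ the \emph{cliques}.

\begin{lem}\label{lem:tripod}
For all $t,d,\rho$ there exists $c_1$ with the following property. Suppose that $G$ has no $K_{3,t}$ minor and that $|C^-(q)|\le m$ for every vertex $q$, where $m\ge1$. Let $u,v,p$ be distinct vertices. Then at most $c_1m$ vertices of $C(u)\cap C(v)$ are joined to $p$ by a walk of length at most $\rho$ avoiding $u$ and $v$.
\end{lem}

\begin{proof}
Discard the at most $3m$ vertices in $C^-(u)\cup C^-(v)\cup C^-(p)$. For each remaining vertex $x$, let $P_x$ be a walk as in the statement. Take shortest paths from $x$ to $u$ and to $v$, and let $S_x$ be the set of their vertices other than $u$ and $v$. Then $S_x$ is a connected subset of $B(x,d-1)$ of size at most $2d$. It is adjacent to $u$ and $v$, and it contains none of $u,v,p$.

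For distinct remaining vertices $x$ and $z$, draw an arc from $x$ to $z$ if $S_x\cup P_x$ meets $B(z,d-1)$. All outdegrees are at most $D:=(2d+\rho+1)m$, so the underlying graph is $(2D+1)$-colourable. Suppose that it has an independent set $x_1,\dots,x_t$. Then the sets $S_{x_i}$ are disjoint, and $P_{x_i}$ meets only $S_{x_i}$ among them. Follow each $P_{x_i}$ from $p$, stopping just before it first enters $S_{x_i}$. The union of these segments, together with $\{u\}$, $\{v\}$ and the sets $S_{x_i}$, gives a $K_{3,t}$ minor. Hence at most $(t-1)(2D+1)$ vertices remain.
\end{proof}

If $x\in C(p)$ lies outside $C^-(u)\cup C^-(v)$, then a shortest path from $x$ to $p$ avoids $u$ and $v$. Taking $\rho=d$ therefore gives
\begin{equation}\label{eq:three}
|C(u)\cap C(v)\cap C(p)|\le(c_1+2)m\qquad\text{for distinct }u,v,p.
\end{equation}

\section{Proof of Theorems \ref{thm:main}--\ref{thm:cyclic}}\label{sec:proof}

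We need two classical facts about the chromatic index $\chi'$ and the fractional chromatic index $\chi'_f$ of loopless multigraphs. Part (a) is due to Goldberg \cite{Gol} and Andersen \cite{And}, and part (b) to Kahn \cite{Kah}.

\begin{lem}\label{lem:edge}
\begin{enumerate}
\item[(a)] If a multigraph $F$ has maximum degree at most $D$, and any three vertices span at most $E$ edges, then $\chi'(F)\le\max\{E,(5D+2)/4\}$.
\item[(b)] For every $\gamma>0$ there exists $D_0$ such that $\chi'(F)\le(1+\gamma)\chi'_f(F)+D_0$ for every multigraph $F$.
\end{enumerate}
\end{lem}

A \emph{triple} is a set $T$ of three vertices of $G$, and its cliques are the sets $C(u)$ with $u\in T$. Let $e(T)$ be the number of vertices lying in at least two cliques of $T$. Let $\tau$ be the maximum of $e(T)$ over all triples, or $0$ if there are none. All three theorems are consequences of the following one.

\begin{thm}\label{thm:tech}
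For all $t,d\ge1$ and $\eps>0$ there exists $\delta>0$ with the following property. Let $G$ have no $K_{3,t}$ minor, let $X\subseteq V(G)$, and let $1\le m\le\delta M$. Suppose that $|C(v)|\le M$ and $|C^-(v)|\le m$ for every vertex $v$. Then $Q:=G^{2d}[X]$ satisfies
\[\text{\rm(a)}\ \ \chi(Q)\le\max\{\tau,(\tfrac54+\eps)M\},\qquad\text{\rm(b)}\ \ \chi(Q)\le\chi_f(Q)+\eps M.\]
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:main}--\ref{thm:cyclic}]
Take $d=k/2$, $X=V(G)$, $M=M(\Delta,d)$ and $m=M(\Delta,d-1)$. Since $M\ge(\Delta-1)m$, Theorem~\ref{thm:tech} applies when $\Delta$ is large. Any two of the vertices counted by $e(T)$ share a clique, so $\tau\le\omega(G^k)$. This gives Theorem~\ref{thm:structure}.

A graph on three vertices has a vertex of even degree. Applied to $G^d[T]$, this shows that some vertex of $T$ lies in exactly one or exactly three cliques of $T$. Thus $2e(T)+1\le3M$, and Theorem~\ref{thm:main} follows by taking $\eps=\frac18$.

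For Theorem~\ref{thm:cyclic}, use the vertex--face incidence graph, which embeds in $\Sigma$. Let $X$ be the set of original vertices, and take $d=m=1$, $M=\Delta^*$ and $\eps=\frac18$. Proper colourings of $Q$ are cyclic colourings, and $2\tau\le3M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
We first outline the proof of (a). Using the order from Lemma~\ref{lem:order}, we give each vertex of $X$ at most two \emph{hubs}, both at distance exactly $d$ from it. We then colour $X$ in an order in which each vertex has few earlier neighbours, apart from those with which it shares a hub. Viewing a vertex as an edge between its hubs gives a multigraph. An edge-colouring of this multigraph, slightly padded, provides palettes from which colours can be chosen greedily.

This would need too many colours at a triple $T$ with $e(T)$ larger than $\frac54M$. We therefore contract such triples in the multigraph and colour almost all of their edges by Hall's theorem. The few vertices coloured before that step are made to have distinct colours, and as a result no colour is wasted.

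For the details, assume $\eps\le\frac14$ and put $\eta:=\eps/5$ and $\rho:=4d+1$. Let $<$ be the order and $c_0$ the constant given by Lemma~\ref{lem:order} for walks of length $\rho':=2d(\rho+1)$. Put
\[c:=3c_0,\qquad R:=\lceil4c^3/\eta\rceil,\qquad \delta_j:=(5R)^{-2j}\quad(0\le j\le R).\]
We write $O(m)$ for a quantity bounded by $m$ times a function of $t,d,\eps$. As $m\ge1$, this includes constants. We choose $\delta$ last, so that every $O(m)$ term below is negligible compared with $\eta\delta_RM/R$. The available colours are $1,\dots,K$, where
\[K:=\big\lfloor\max\{\tau,(\tfrac54+\eps)M\}\big\rfloor\ge\max\{\tau,(\tfrac54+4\eta)M\}.\]

\step{Step 1: Heavy triples.}
A triple $T$ is \emph{heavy} if $e(T)>(\frac54+\eta)M$. Since each clique has size at most $M$, a heavy triple has the following properties.
\begin{enumerate}
\item[(H1)] Any two of its cliques share more than $M/4$ vertices.
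\item[(H2)] At most $3M-2e(T)<(\frac12-2\eta)M$ vertices lie in exactly one of its cliques.
\item[(H3)] Each of its cliques has at least $2e(T)-2M>(\frac12+2\eta)M$ vertices in the union of the other two.
\end{enumerate}

Distinct heavy triples $T$ and $T'$ are disjoint. Otherwise one of $T\cap T'$ and $T'\setminus T$ is a single vertex. Apply (H3) to the clique of $T'$ at that vertex. We obtain more than $(\frac12+2\eta)M$ vertices, each lying in a clique of $T$ and in $C(b)$ for some $b\in T'\setminus T$. By \eqref{eq:three}, all but $O(m)$ of them lie in exactly one clique of $T$. This contradicts (H2).

Partition $V(G)$ into \emph{blocks}, namely the heavy triples and singletons. Order the blocks by their $<$-least elements. This defines a total preorder $\preceq$ on $V(G)$ whose ties are the blocks, and we use the same symbol to compare vertices with blocks. Let $G^+$ be obtained from $G$ by making each heavy triple a triangle. Let $W(x)$ be the set of vertices $p$ such that some walk in $G^+$ of length at most $\rho$ from $x$ to $p$ has no vertex $\prec p$. We show that
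\begin{equation}\label{eq:W}
|W(x)|\le c\qquad\text{for every }x\in V(G).
\end{equation}

Let $a,b$ be distinct vertices of a heavy triple $T$. Each $y\in C(a)\cap C(b)$ gives a walk in $G$ from $a$ to $b$ of length at most $2d$, whose vertices other than $a,b$ lie in $B(y,d-1)$. If this walk has a vertex $<\min T$, then its $<$-least vertex lies in $W_{\rho'}(a)\cap B(y,d-1)$. This happens for at most $c_0m$ vertices $y$. By (H1), some such walk has no vertex $<\min T$. Now take a walk witnessing $p\in W(x)$. Replace its new edges by these walks, and continue in the same way from $p$ to the $<$-least vertex $p_0$ of its block. This shows that $p_0\in W_{\rho'}(x)$, which proves \eqref{eq:W}.

If $u,v\notin\{a,b\}$, then by (H1) we can instead choose $y$ outside $C^-(u)\cup C^-(v)$, and the walk from $a$ to $b$ then avoids $u$ and $v$. Lemma~\ref{lem:tripod} therefore extends to $G^+$:
\begin{enumerate}
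\item[(T)] For distinct $u,v,p$, only $O(m)$ vertices of $C(u)\cap C(v)$ are joined to $p$ by a walk in $G^+$ of length at most $\rho$ avoiding $u$ and $v$.
\end{enumerate}

\step{Step 2: Hubs and anchors.}
For $x\in X$, list $B(x,d)$ in $\preceq$-increasing order, breaking ties by $<$. Stop at the first vertex in $B(x,d-1)$ or at the third vertex, whichever comes first. The zero, one or two vertices listed before it are the \emph{hubs} of $x$. We now remove some hubs and partition $X$ into sets $X_0,\dots,X_R$.

First, whenever a pair of vertices is the hub set of at most $\delta_RM$ members of $X$, remove the second hub from all these members. After this operation, a \emph{bundle} is a maximal set of members of $X$ with the same nonempty hub set. Bundles and their hub sets are fixed from now on. Each vertex of $G$ is a hub of at most $1+1/\delta_R$ bundles.

Next, put the vertices without hubs into $X_0$. Split each bundle $Y$ into $R$ parts of size at most $\lceil|Y|/R\rceil$, and put the $j$th part into $X_j$.

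Finally, for each bundle $Y$ with two hubs, choose $i\in[1,R]$ with $\delta_iM<|Y|\le\delta_{i-1}M$. Remove the second hub from the vertices in its parts $j<i$. Remove both hubs from the vertices in its $i$th part, and move them to $X_0$. Leave its parts $j>i$ unchanged.

From now on the hubs of a vertex $x$ are those that remain. The \emph{anchor} $a(x)$ is the first vertex in the list of $B(x,d)$ that is not a hub. The \emph{key} of $x$ consists of its hub set and its anchor. Put $s_0:=2M/R$ and $s_j:=2\delta_jM$ for $j\ge1$. Then:
\begin{enumerate}
\item[(K1)] Each hub of $x$ is $\preceq a(x)$ and lies outside $B(x,d-1)$. Every other vertex of $B(x,d)$ is $\succeq a(x)$.
\item[(K2)] At most $s_j$ vertices of $X_j$ have the same key.
\item[(K3)] For $j\ge1$, each vertex of $G$ lies in at most $2/\delta_{j-1}$ distinct hub sets of members of $X_j$.
\end{enumerate}
Property (K1) is immediate. Property (K3) holds because a member of $X_j$ keeps two hubs only if its bundle has size greater than $\delta_{j-1}M$. For (K2), fix a key with anchor $a$. If it has two hubs, use \eqref{eq:three}. If it has one hub $u$, then each vertex with this key lies in $C^-(a)$, or is one of at most $\delta_jM$ vertices that originally had hubs $u$ and $a$. If it has no hub, then each such vertex lies in $C^-(a)$ or in the moved part of a bundle with hub $a$. There are at most $M/R+O(m)$ of these.

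We record that
\begin{equation}\label{eq:s}
c^3s_0\le\tfrac12\eta M,\qquad c^3s_j\le\tfrac12\eta R\delta_jM\le\frac{\eta M}{50R}\quad(j\ge1).
\end{equation}

\step{Step 3: The order of colouring.}
Let $T$ be a heavy triple and let $x$ lie in a clique of $T$. Call $x$ an \emph{early} vertex of $T$ if $a(x)\preceq T$. Otherwise, by (K1), every vertex of $B(x,d)\cap T$ is a hub of $x$. In that case $x$ is an \emph{outer} vertex of $T$ if it has one hub in $T$, and an \emph{inner} vertex of $T$ if it has two. A vertex of $X$ that is not inner for any heavy triple is \emph{ordinary}. Outer vertices are ordinary.

Form $Q^+$ from $Q$ by joining, for each heavy triple $T$, every early vertex of $T$ to all other early vertices and all outer vertices of $T$. We shall colour $Q^+$ properly, running through the blocks in increasing order. At each block we first colour, one at a time, the ordinary vertices whose anchor is in the block. If the block is a heavy triple, we then colour all its inner vertices simultaneously.

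When the inner vertices of $T$ are due, no outer vertex of $T$ has been coloured. Every early vertex $z$ of $T$ has been, because if $z$ is inner for $T'$ then $T'\prec a(z)\preceq T$.

A \emph{predecessor} of $x$ is a neighbour in $Q^+$ that is coloured strictly before $x$. It is \emph{foreign} if it has no hub in common with $x$. An inner vertex with hubs $u,v$ is \emph{clean} if all its predecessors lie in $C(u)\cup C(v)$.

\begin{claim}
\begin{enumerate}
\item[(i)] A heavy triple has at most $c^3s_j$ early vertices in $X_j$.
\item[(ii)] Among the foreign predecessors of any $x\in X$, at most $c^3s_j$ are ordinary vertices of $X_j$, and $O(m)$ are inner vertices.
\item[(iii)] All but $O(m)$ inner vertices of a heavy triple are clean.
\end{enumerate}
\end{claim}

By \eqref{eq:W}, at most $c^3$ keys have all their vertices in a given set $W(x)$. We use this with (K2).

For (i), fix $u\in T$ and let $z$ be early. Walk from $u$ to a vertex of $T\cap B(z,d)$, and then along shortest paths to $z$ and on to a vertex $p$ of the key of $z$. By (K1), every vertex before the end is $\succeq a(z)\succeq p$. So the key of $z$ lies in $W(u)$, and (i) follows.

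For (ii) and (iii), let $z$ be a predecessor of $x$. Choose $w\in B(x,d)$ and $w'\in B(z,d)$ as follows. If $xz\in E(Q)$, take $w=w'$. Otherwise take both in a heavy triple for which $xz$ was added; then neither $x$ nor $z$ is inner for that triple, and one of them is early. Let $P$ be the walk in $G^+$ that follows a shortest path from $x$ to $w$, steps to $w'$ if necessary, and follows a shortest path to $z$. Its vertices other than $w,w'$ lie in $B(x,d-1)\cup B(z,d-1)$.

Suppose that $z$ is foreign and ordinary. Then $a(z)\preceq a(x)$. We also have $w,w'\succeq a(z)$. For an edge of $Q$ this holds because $w$ is not a common hub, and for an added edge because one of its ends is early. So every vertex of $P$ is $\succeq a(z)$. Extending $P$ as in (i) shows that the key of $z$ lies in $W(x)$. This gives the first bound in (ii).

Suppose that $z$ is foreign and inner for $T'$. Then $T'\prec a(x)$ and $T'\prec a(z)$. If $w'\in T'$, then the edge belongs to $Q$, and $w=w'$ is a common hub by (K1). So $w'\notin T'$, and every vertex of $P$ is $\succ T'$. Hence both hubs of $z$ lie in $W(x)$, and $P$ avoids them. There are at most $c^2$ choices for these hubs, and (T) with $p=x$ allows $O(m)$ vertices $z$ for each. This proves (ii).

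Finally, let $x$ be inner for $T$ with hubs $u,v$, and suppose that $z\notin C(u)\cup C(v)$. If $w\in T$, then the edge belongs to $Q$ and $w=w'\in\{u,v\}$, which is impossible. So $w,w'\notin T$. Since $z$ is coloured before $x$, its anchor or one of its hubs is $\preceq T$. Extend $P$ along a shortest path to that vertex. The resulting walk avoids $u$ and $v$, and a $\preceq$-least vertex $p$ on it satisfies $p\preceq T$. Prefixing a shortest path from $u$ to $x$ shows that $p\in W(u)$. There are three choices for $\{u,v\}$ and at most $c$ for $p$, so (iii) follows from (T). This proves the claim.

By the claim and \eqref{eq:s}, each heavy triple has at most $\eta M$ early vertices, and each vertex has at most $\eta M$ foreign predecessors.

\step{Step 4: Palettes.}
Fix $j\in[1,R]$. A \emph{class} of $X_j$ is a maximal set of ordinary vertices of $X_j$ with the same hub set. Define a multigraph $F_j$ whose vertices are the blocks together with some auxiliary vertices. A class $Z$ contributes $|Z|+D_j$ parallel edges, where $D_j:=\lfloor\eta R\delta_jM\rfloor$. If the hubs of $Z$ lie in two different blocks, these edges join those blocks. Otherwise they join the block containing the hubs to a new auxiliary vertex. Call $D_j$ of these edges \emph{padding}. By (K3), the number of padding edges at a block is at most
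\begin{equation}\label{eq:pad}
\frac{6}{\delta_{j-1}}\,D_j\le\frac{\eta M}{4R}.
\end{equation}

The bundles with a given hub have total size at most $M$, and there are $O(m)$ of them. So a singleton block has degree at most $M/R+O(m)+\eta M/(4R)\le(1+\eta)M/R$.

Now let $T$ be heavy. Each member of a bundle with exactly one hub in $T$ is early or lies in exactly one clique of $T$. By (H2), these bundles have total size at most $M/2$, so they contribute at most $M/(2R)+O(m)$ vertices to $X_j$. An ordinary member of a bundle with two hubs in $T$ is early, and $X_j$ contains at most $\eta M/(50R)$ early vertices of $T$. With \eqref{eq:pad}, this gives
\begin{equation}\label{eq:degT}
\deg_{F_j}(T)\le(\tfrac12+\eta)M/R.
\end{equation}

We check that any three vertices of $F_j$ span at most $(\frac54+2\eta)M/R$ edges. If one of them is auxiliary, then all these edges have a common end. If one is a heavy triple, take half the sum of the three degrees. Otherwise the three vertices form a triple $J$ of $G$ that is not heavy. They then span at most $e(J)/R+3$ edges apart from padding, and at most $3\eta M/(4R)$ padding edges. By Lemma~\ref{lem:edge}(a),
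\[\chi'(F_j)\le(\tfrac54+2\eta)M/R.\]

Properly edge-colour $F_1,\dots,F_R$ with pairwise disjoint sets of colours. The \emph{palette} of a class is the set of colours on its edges. The vertices of $X_0$ share a palette of $\lfloor\eta M\rfloor$ further colours. In total we have used at most $(\frac54+3\eta)M\le K$ colours. Distinct classes with hubs in a common block have disjoint palettes.

Let $T$ be heavy and $u\in T$. Let $\Pi_u$ be the union of the palettes of all classes that contain an outer vertex of $T$ with hub $u$. Let $I_u$ be the set of inner vertices of $T$ with hub $u$. The three sets $\Pi_u$ are pairwise disjoint. The members of the classes defining $\Pi_u$ lie in $C(u)\setminus I_u$. So \eqref{eq:pad} and \eqref{eq:degT} give
\begin{equation}\label{eq:Pi}
\sum_{u\in T}|\Pi_u|\le(\tfrac12+\eta)M\qquad\text{and}\qquad|\Pi_u|+|I_u|\le(1+\tfrac14\eta)M.
\end{equation}

\step{Step 5: The colouring.}
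We follow the order from Step 3 and keep the partial colouring of $Q^+$ proper.

\smallskip
\noindent{\bf Case 1:} The inner vertices of a heavy triple $T$ are due.

Let $I$ be the set of these vertices, and let $E$ be the set of colours on the early vertices of $T$. The early vertices form a complete subgraph of $Q^+$, so their colours are distinct. For $u\in T$, let $P_u$ consist of $\Pi_u\setminus E$ and the colours of the early vertices in $C(u)$. For $x\in I$ with hubs $u,v$, let $L(x)$ be the set of colours that are not in $P_u\cup P_v$ and do not appear on a foreign predecessor of $x$.

A predecessor of $x$ in $C(u)\cup C(v)$ is early, so its colour lies in $P_u\cup P_v$. Thus $L(x)$ avoids the colours of all predecessors of $x$. Moreover, if $x$ is clean, then $L(x)$ is exactly the complement of $P_u\cup P_v$.

We give the vertices of $I$ distinct colours from their lists. To verify Hall's condition, let $A\subseteq I$ be nonempty.

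Suppose first that each of the three pairs in $T$ is the hub set of a clean vertex of $A$. Then the lists on $A$ cover every colour that lies in at most one set $P_u$. A colour in two of these sets is the colour of an early vertex lying in two cliques of $T$. There are at most $e(T)-|I|$ such vertices. So the lists cover at least $K-e(T)+|I|\ge|A|$ colours.

Otherwise the clean vertices of $A$ have at most two different hub sets. We choose $x\in A$ and name its hubs $u,v$ so that every clean vertex of $A$ lies in $I_u$ and $|\Pi_v|\le(\frac14+\frac12\eta)M$. If two hub sets occur, let $u$ be their common vertex, let $v$ be whichever of the other two vertices of $T$ has the smaller set $\Pi_v$, and let $x$ be a clean vertex with hubs $u,v$. If at most one occurs, take any $x\in A$, clean if possible, and name its hubs so that $|\Pi_v|\le|\Pi_u|$. In both cases \eqref{eq:Pi} gives the bound on $|\Pi_v|$. Now
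\begin{align*}
|L(x)|&\ge K-|\Pi_u|-|\Pi_v|-|E|-\eta M\\
&\ge K-(\tfrac54+3\eta)M+|I_u|\ \ge\ |I_u|+\eta M\ \ge\ |A|,
\end{align*}
where the last inequality uses part (iii) of the claim. So Hall's condition holds.

\smallskip
\noindent{\bf Case 2:} An ordinary vertex $x\in X_j$ is due.

Give $x$ a colour from its palette that appears on no foreign predecessor and, if $j\ge1$, on no other member of its class. Ordinary vertices outside $X_j$ use other colours. So by the claim, foreign predecessors exclude at most $c^3s_j+O(m)$ colours of the palette. By \eqref{eq:s}, this is less than $\lfloor\eta M\rfloor$ if $j=0$, and at most $D_j$ if $j\ge1$. Hence a suitable colour exists.

Suppose that a predecessor of $x$ has the same colour, and let $z$ be one that was coloured earliest. Then $x$ and $z$ share a hub $u$. If $z$ were ordinary, it would be in the class of $x$ or have a disjoint palette. So $z$ is inner for a heavy triple $T\ni u$. Since $x$ is ordinary and comes later, it is an outer vertex of $T$, and its colour lies in $\Pi_u$. The colour of $z$ is not in $\Pi_u\setminus E$, in the notation of Case 1. So the common colour appears on an early vertex of $T$. That vertex is a predecessor of $x$ and was coloured before $z$, a contradiction.

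All of $Q^+$ is thus properly coloured with $K$ colours, which proves (a).

\step{Step 6: The fractional bound.}
Repeat the argument, declaring no triple to be heavy. Then $Q^+=Q$ and all vertices are ordinary. Steps 2 and 3 and Case 2 of Step 5 are unchanged, and they show that
\[\chi(Q)\le\eta M+\sum_{j=1}^R\chi'(F_j).\]
Let $F$ be the multigraph with $\lfloor|Y|/R\rfloor$ parallel edges for each bundle $Y$. These edges join the two hubs of $Y$, or join its single hub to a new vertex. Replacing each edge of $F$ by $R$ parallel edges gives a multigraph whose line graph is isomorphic to a subgraph of $Q$. Hence $\chi'_f(F)\le\chi_f(Q)/R$. Also $F$ has maximum degree at most $M/R$, so $\chi'_f(F)\le 2M/R$. Lemma~\ref{lem:edge}(b) with $\gamma=\eta/4$ now gives $\chi'(F)\le(\chi_f(Q)+\eta M)/R$.

Delete from $F_j$ the padding and at most one edge per bundle, so that each bundle $Y$ accounts for at most $\lfloor|Y|/R\rfloor$ edges. The line graph of what remains is isomorphic to a subgraph of the line graph of $F$. By \eqref{eq:pad}, the deleted edges form a multigraph of maximum degree at most $\eta M/R$, which needs at most $2\eta M/R$ colours. Thus $\chi'(F_j)\le(\chi_f(Q)+3\eta M)/R$, and $\chi(Q)\le\chi_f(Q)+4\eta M$. This proves (b).
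\end{proof}

\section{Concluding remarks}\label{sec:end}

The threshold $\Delta_0$ given by our proof is enormous even for planar graphs and $k=2$, and Wegner's conjecture remains open for $4\le\Delta<\Delta_0$. The same applies to Borodin's conjecture for the face sizes below our threshold that were not previously settled. Our threshold also grows with $k$, which we expect to be unnecessary.

\begin{conjecture}
In Theorem~\ref{thm:main}, the threshold $\Delta_0$ can be chosen to depend only on $\Sigma$.
\end{conjecture}

The asymptotic bounds of \cite{HHMR,AEH} hold for list colouring. Our proof does not extend to that setting, because both the palettes and the count in Case 1 rely on a common set of colours. Nor does it cover odd $k$. There, two deep vertices also conflict when their hubs are adjacent, so edge-colouring would have to be replaced by a form of strong edge-colouring.

\begin{thebibliography}{99}

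\bibitem{AH} G. Agnarsson and M. M. Halld\'orsson, Coloring powers of planar graphs, \emph{SIAM J. Discrete Math.} 16 (2003), 651--662.

\bibitem{AEH} O. Amini, L. Esperet and J. van den Heuvel, A unified approach to distance-two colouring of graphs on surfaces, \emph{Combinatorica} 33 (2013), 253--296.

\bibitem{And} L. D. Andersen, On edge-colourings of graphs, \emph{Math. Scand.} 40 (1977), 161--175.

\bibitem{Bor} O. V. Borodin, Solution of Ringel's problems on vertex-face coloring of plane graphs and coloring of 1-planar graphs (in Russian), \emph{Metody Diskret. Analiz.} 41 (1984), 12--26.

\bibitem{Cra} D. W. Cranston, Coloring, list coloring, and painting squares of graphs (and other related problems), \emph{Electron. J. Combin.}, Dynamic Survey DS25 (2023).

\bibitem{DMW} V. Dujmovi\'c, P. Morin and D. R. Wood, Layered separators in minor-closed graph classes with applications, \emph{J. Combin. Theory Ser. B} 127 (2017), 111--147.

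\bibitem{Gol} M. K. Goldberg, On multigraphs of almost maximal chromatic class (in Russian), \emph{Diskret. Analiz} 23 (1973), 3--7.

\bibitem{HJT} S. G. Hartke, S. Jahanbekam and B. Thomas, The chromatic number of the square of subcubic planar graphs, arXiv:1604.06504.

\bibitem{HHMR} F. Havet, J. van den Heuvel, C. McDiarmid and B. Reed, List colouring squares of planar graphs, arXiv:0807.3233.

\bibitem{HK} M. Hebdige and D. Kr\'al', Third case of the Cyclic Coloring Conjecture, \emph{SIAM J. Discrete Math.} 30 (2016), 525--548.

\bibitem{HS} P. Hell and K. Seyffarth, Largest planar graphs of diameter two and fixed maximum degree, \emph{Discrete Math.} 111 (1993), 313--322.

\bibitem{HW} J. van den Heuvel and D. R. Wood, Improper colourings inspired by Hadwiger's conjecture, \emph{J. London Math. Soc.} 98 (2018), 129--148; extended version arXiv:1704.06536.

\bibitem{Kah} J. Kahn, Asymptotics of the chromatic index for multigraphs, \emph{J. Combin. Theory Ser. B} 68 (1996), 233--254.

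\bibitem{KY} H. A. Kierstead and D. Yang, Orderings on graphs and game coloring number, \emph{Order} 20 (2003), 255--264.

\bibitem{KYY} H. A. Kierstead, D. Yang and J. Yi, On coloring numbers of graph powers, \emph{Discrete Math.} 343 (2020).

\bibitem{MT} B. Mohar and C. Thomassen, \emph{Graphs on Surfaces}, Johns Hopkins University Press, 2001.

\bibitem{MS} M. Molloy and M. R. Salavatipour, A bound on the chromatic number of the square of a planar graph, \emph{J. Combin. Theory Ser. B} 94 (2005), 189--213.

\bibitem{NPW} E. Nevo, G. Pineda-Villavicencio and D. R. Wood, On the maximum order of graphs embedded in surfaces, \emph{J. Combin. Theory Ser. B} 119 (2016), 28--41; arXiv:1312.1753.

\bibitem{OP} O. Ore and M. D. Plummer, Cyclic coloration of plane graphs, in \emph{Recent Progress in Combinatorics}, Academic Press, 1969, 287--293.

\bibitem{Tho} C. Thomassen, The square of a planar cubic graph is 7-colorable, \emph{J. Combin. Theory Ser. B} 128 (2018), 192--218.

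\bibitem{Tis} S. A. Tishchenko, Maximum size of a planar graph with given degree and even diameter, \emph{European J. Combin.} 33 (2012), 380--396.

\bibitem{Weg} G. Wegner, Graphs with given diameter and a coloring problem, Technical report, University of Dortmund, 1977.

\end{thebibliography}

\end{document}
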